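\documentclass[11pt,a4paper]{amsart}
\title{$K$-theory with coefficients and strongly self-absorbing $C^{*}$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nh}{\mathcal{N}}
\newcommand{\Qh}{\mathcal{Q}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
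\newcommand{\bK}{\mathbf{K}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nat}{\mathrm{Nat}}

\begin{document}
\begin{abstract}
Let $\A$ and $\B$ be separable $C^*$-algebras, where $\B$ is nuclear and $\A$ is nuclear or merely has the slice map property. Without assuming the UCT, we show that $KL(\A,\B)$ is the group of natural transformations $K_0(\Nh\otimes\A)\to K_0(\Nh\otimes\B)$, where $\Nh$ runs over the separable, not necessarily self-adjoint, operator algebras. It follows that $K$-theory with these coefficients classifies all unital Kirchberg algebras and, together with finiteness, all strongly self-absorbing $C^*$-algebras. We apply this to crossed products by permutation actions, and to the $K$-homology of reduced $C^*$-algebras of hyperbolic groups.
\end{abstract}
\maketitle

\section{Introduction}
A unital separable $C^*$-algebra $\D\neq\C$ is \emph{strongly self-absorbing} if the first factor embedding of $\D$ into $\D\otimes\D$ is approximately unitarily equivalent to an isomorphism (\cite{TW}). An algebra $\A$ \emph{absorbs} $\D$ if $\A\cong\A\otimes\D$. Hirshberg and Winter showed in \cite{HW} that, for each known $\D$, absorption passes from $\A$ to the crossed product of $\A^{\otimes n}$ by a group of permutations of the factors. They asked for an argument which applies to an arbitrary $\D$.

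For the Jiang-Su algebra $\Zh$, much more is now known, at least for simple nuclear algebras (\cite{OpenAI,Gardella}). The question about arbitrary $\D$ is of a different nature, because the known examples are exactly those which satisfy the universal coefficient theorem (UCT) of \cite{RS}; see \cite{TWW}. Under the UCT, permutation actions can be analyzed by means of $K$-theory (\cite{KN}). What makes $K$-theory effective is that homomorphisms between $K$-groups can be lifted to $KK$-theory. More precisely, the multicoefficient theorem of Dadarlat and Loring (\cite{DL}) identifies $KL(\A,\B)$ with the group of natural homomorphisms between the $K$-groups with coefficients in $\Z$ and $\Z/n$. For nuclear $\A$, that statement is equivalent to the UCT (\cite{Dadarlat}). Whether all separable nuclear $C^*$-algebras satisfy the UCT is a central open problem (\cite{STW}).

We prove a multicoefficient theorem which needs no UCT, by allowing more coefficients. An \emph{operator algebra} will mean a separable closed subalgebra $\Nh$ of a $C^*$-algebra, not necessarily self-adjoint or unital. The morphisms are the completely contractive homomorphisms. For a $C^*$-algebra $\A$, consider the functor
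$$
\bK(\A):\ \Nh\longmapsto K_0(\Nh\otimes\A),
$$
where $\otimes$ is the spatial tensor product. The groups $K_*(\A)$ and $K_*(\A;\Z/n)$ are values of $\bK(\A)$ on commutative $C^*$-algebras. Every $x\in KK(\A,\B)$ induces a natural transformation $\bK(x):\bK(\A)\to\bK(\B)$.

We say that $\A$ has the \emph{slice map property} if the following holds for every closed subspace $V$ of a $C^*$-algebra $\Ch$: an element $T\in\Ch\otimes\A$ lies in $V\otimes\A$ whenever $(\id\otimes\omega)(T)\in V$ for all $\omega\in\A^*$. The completely bounded approximation property implies this. So it holds for nuclear $C^*$-algebras, and for reduced $C^*$-algebras of weakly amenable discrete groups.

\begin{Thm}\label{main}
Let $\A$ be a separable $C^*$-algebra with the slice map property, and let $\B$ be a separable nuclear $C^*$-algebra.
\begin{enumerate}
\item The map $x\mapsto\bK(x)$ induces an isomorphism
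$$
KL(\A,\B)\cong\Nat\big(\bK(\A),\bK(\B)\big).
$$
\item Let $\A'$ be separable with the slice map property, and suppose $x\in KK(\A',\A)$ is such that $\bK(x)$ is invertible. Then composition with $x$ is an isomorphism $KK_*(\A,\B)\to KK_*(\A',\B)$. In particular, if $\A$ and $\A'$ are nuclear, then $x$ is a $KK$-equivalence.
\end{enumerate}
\end{Thm}

The first consequence is a classification by $K$-groups, with no UCT hypothesis.

\begin{Cor}\label{classification}
Let $\A$ and $\B$ be unital Kirchberg algebras, or else finite strongly self-absorbing $C^*$-algebras. Then $\A\cong\B$ if and only if there is a natural isomorphism $\bK(\A)\cong\bK(\B)$ which carries $[1_\A]\in K_0(\A)$ to $[1_\B]$.
\end{Cor}

Infinite strongly self-absorbing algebras are Kirchberg algebras, so they are covered as well.

Next, let $\D$ be any strongly self-absorbing $C^*$-algebra and let $G\subseteq S_n$. Call $(\D,G)$ \emph{absorbing} if the conclusion of \cite[Theorem 1.1]{HW} holds for this pair. That is, $\A\times_\alpha G$ absorbs $\D$ whenever $\alpha$ is an action of $G$ on a separable $C^*$-algebra $\A$ for which there is a unital equivariant $*$-homomorphism $\D^{\otimes n}\to\M(\A)_\infty\cap\A'$. Here $\M(\A)_\infty$ is the sequence algebra of the multiplier algebra, and $\A'$ denotes the commutant.

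\begin{Cor}\label{permutations}
Let $\D$ be an arbitrary strongly self-absorbing $C^*$-algebra.
\begin{enumerate}
\item $(\D,G)$ is absorbing if and only if, for $\F=(\D^{\otimes n})^G$, the map $K_0(\Nh\otimes\F)\to K_0(\Nh\otimes\F\otimes\D)$ is injective for every operator algebra $\Nh$.
\item $(\D,G)$ is absorbing if every element of $G$ has a fixed point.
\item $(\D,G)$ is absorbing for all $G$ as soon as it is absorbing for each cyclic group $\Z/p\subseteq S_p$ of prime order.
\end{enumerate}
\end{Cor}

We do not settle the remaining case of the question of Hirshberg and Winter, namely cycles of prime length, nor do we settle the UCT problem.

Theorem \ref{main} also applies to algebras for which the UCT is known to be false. By \cite{Skandalis}, $C^*_r(\Gamma)$ is such an algebra whenever $\Gamma$ is an infinite hyperbolic group with property (T). We show that this failure cannot be seen from a nuclear algebra in the second variable.

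\begin{Cor}\label{hyperbolic}
Let $\Gamma$ be a hyperbolic group and let $\A=C^*_r(\Gamma)$. For every separable nuclear $\B$, the UCT sequence
$$
0\to\mathrm{Ext}\big(K_{*+1}(\A),K_*(\B)\big)\to KK(\A,\B)\to\mathrm{Hom}\big(K_*(\A),K_*(\B)\big)\to0
$$
is exact. In particular, the $K$-homology of $C^*_r(\Gamma)$ is determined by its $K$-theory.
\end{Cor}

The proof of Theorem \ref{main} uses the expressions $1-\sum_l b_l\otimes a_l$, where the $a_l$ are generators of $\A$ and the operators $b_l$ are chosen to make the expression invertible. We show that a perturbation of a representation of $\A$ which keeps enough of these expressions invertible is similar to an approximate $*$-homomorphism. We also show that the homotopy classes of such perturbations form the group $K_1(\Nh\otimes\B)$, for a suitable $\Nh$.

The closest earlier results that we know of describe $KL$ as an inverse limit of controlled $KK$-groups (\cite{WY}), or of homotopy classes of maps out of a shape system (\cite{CS}; see also \cite{Carrion}). Those descriptions do not involve $K$-groups of tensor products. Lemma \ref{Higman} is a form of Higman's linearization trick. Lemma \ref{similarity} adapts the scaling arguments of robust control theory (see \cite{PD}), and is related to the similarity theorem of Shalit and Shamovich (\cite{SS}). Corollary \ref{hyperbolic} rests on Lafforgue's work (\cite{Lafforgue10,Lafforgue12}).

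\section{Preliminaries}
We write $\Kh$ for the compact operators, $\odot$ for the algebraic tensor product, and $S$ for suspension. For a Banach algebra $R$, we let $R^+$ be $R$ with a new unit adjoined, and $\GL(R)$ the group of invertible elements of $1+R\subseteq R^+$. Thus $K_1(R)=\varinjlim\pi_0\GL(M_n(R))$. Kasparov products are written as compositions.

Fix an operator algebra $\Nh$. Tensoring with $\Nh$ preserves semisplit extensions, since a completely contractive section can be tensored with $\id_\Nh$. The functor $\A\mapsto K_*(\Nh\otimes\A)$ is therefore homotopy invariant, stable, and exact on semisplit extensions. By \cite{Higson}, it factors through $KK$, naturally in $\Nh$. The class of a Cuntz pair $(\varphi,\psi)$ acts on $K_1$ by
\begin{equation}\label{pair}
[u]\longmapsto[(\id\otimes\psi)(u)^{-1}(\id\otimes\varphi)(u)].
\end{equation}

\begin{Rmk}\label{degree}
A natural transformation $\tau:\bK(\A)\to\bK(\B)$ acts on the groups $K_1(\Nh\otimes\A)=K_0(S\Nh\otimes\A)$, and it is determined by this action. Indeed, Bott periodicity is a chain of $*$-homomorphisms $\C\to\Kh\to\Ch\leftarrow S^2\C$ which are $KK$-equivalences, where $\Ch$ is the mapping cone of the symbol map of the reduced Toeplitz algebra. After tensoring this chain with $\Nh$, naturality shows that $\tau_{S^2\Nh}$ determines $\tau_\Nh$. We may therefore work with $K_1$ in the proof of Theorem \ref{main}.
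\end{Rmk}

The group $KL(\A,\B)$ is the quotient of $KK(\A,\B)$ by the closure of zero. Write $\bar\N=\N\cup\{\infty\}$. By \cite[Theorem 3.5]{Dadarlat}, $x$ lies in this closure if and only if there is $y\in KK(\A,C(\bar\N,\B))$ with $y(\infty)=x$ and $y(n)=0$ for all $n\in\N$. In that case $\bK(x)=0$, because an invertible function on $\bar\N$ has the same $K_1$-class at $\infty$ as at all large $n$.

The slice map property passes from $\A$ to $\Kh\otimes S\A$, as one sees by approximating the identity of $\Kh\otimes S\C$ by completely contractive maps of finite rank. It also passes to semisplit extensions: first treat the image of $T$ in the quotient, then subtract its lift and treat the remainder in the ideal.

We need the following four results.

\begin{Thm}[\cite{Kasparov}]\label{absorption}
Let $\A,\B$ be separable, with $\B$ nuclear. Let $\rho$ be a faithful unital representation of $\A^+$ of infinite multiplicity on a separable Hilbert space. For every $*$-homomorphism $\psi:\A\to\M(\Kh\otimes\B)$, the sum $\psi\oplus(\rho\otimes1)$ is unitarily equivalent to $\rho\otimes1$ modulo $\Kh\otimes\B$.
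\end{Thm}

\begin{Thm}[\cite{EH}, Section 3]\label{lifting}
An extension of a separable $C^*$-algebra by a nuclear ideal is semisplit if it remains exact after tensoring with every $C^*$-algebra.
\end{Thm}

\begin{Thm}[\cite{Schafhauser}, Theorems A and C]\label{rigidity}
Two unital separable simple nuclear $\Zh$-absorbing $C^*$-algebras are isomorphic if some unital embedding of one into the other is invertible in $KK$-theory and on traces. Two finite strongly self-absorbing $C^*$-algebras are isomorphic if there is a $KK$-equivalence between them which preserves the class of the unit.
\end{Thm}

\begin{Thm}[\cite{AK}, Section 3]\label{cyclic}
Let $\A,\B$ be separable $G$-$C^*$-algebras, with $G$ finite. If $KK^{G_0}_*(\A,\B)=0$ for all cyclic subgroups $G_0\subseteq G$, then $KK^G_*(\A,\B)=0$.
\end{Thm}

Let $W$ be a linear subspace of a Banach algebra $R$. Denote by $Y(W)$ the set of square matrices $x$ over $W$ such that $1-x$ is invertible over $R^+$. Let $\sim$ be the equivalence relation generated by $x\sim x\oplus0$, and by $x\sim x'$ whenever the segment from $x$ to $x'$ lies in $Y(W)$. A path in $Y(W)$ which stays in a finite dimensional space can be replaced by a polygonal one, so its endpoints are equivalent. In particular, conjugation by a permutation matrix preserves classes.

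\begin{Lemma}\label{Higman}
If $W$ generates a dense subalgebra of $R$, then $x\mapsto[1-x]$ is a bijection from $Y(W)/{\sim}$ onto $K_1(R)$.
\end{Lemma}
\begin{proof}
If $W$ is itself dense, this holds because the invertible elements form an open set. Put $W'=W+\mathrm{span}\,W^2$. Iterating the passage from $W$ to $W'$ exhausts the algebra generated by $W$. So it suffices to show that $Y(W)/{\sim}\to Y(W')/{\sim}$ is bijective.

Write $x\in Y(W')$ as $u+vw$, where $u,v,w$ are rectangular matrices over $W$, and put $\hat x=\left(\begin{smallmatrix}u&v\\w&0\end{smallmatrix}\right)$. Taking Schur complements shows that
$$
\begin{pmatrix}u+(1-s^2)vw&sv\\sw&0\end{pmatrix},\qquad 0\le s\le1,
$$
is a path in $Y(W')$. It joins $x\oplus0$ to $\hat x\in Y(W)$, which proves surjectivity.

Suppose that the segment from $x=u+vw$ to $x'=u'+v'w'$ lies in $Y(W')$. Then
$$
\begin{pmatrix}(1-s)u+su'&v&v'\\(1-s)w&0&0\\sw'&0&0\end{pmatrix},\qquad 0\le s\le1,
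$$
is a path in $Y(W)$. At $s=0$ we may shrink $v'$ to zero, and at $s=1$ we may shrink $v$ to zero. Hence $\hat x\sim\hat x'$ in $Y(W)$. In particular, the class of $\hat x$ does not depend on the decomposition of $x$. It is also unchanged when $x$ is replaced by $x\oplus0$. Thus $x\mapsto\hat x$ is well defined on classes, and it is a left inverse, since for $x\in Y(W)$ we may take $v=w=0$.
\end{proof}

\section{Proof of the main theorem}
Fix a separable $C^*$-algebra $\A$ with the slice map property, and a sequence $a=(a_1,a_2,\dots)$ in $\A$ with dense linear span. Given a tuple $b=(b_1,\dots,b_m)$ in a unital $C^*$-algebra $\Ch$, and a sequence $d$ in any $C^*$-algebra, we write
$$
L_b(d)=1-\sum_{l=1}^m b_l\otimes d_l .
$$
We call $b$ an \emph{$m$-test} if $\|b_l\|\le m$ for all $l$, and $L_b(a)$ has an inverse in $\Ch\otimes\A^+$ of norm at most $m$.

The direct sum $b^m$ of all $m$-tests in $B(\ell^2)$ is again an $m$-test. Let $\Ch_m$ be the unital $C^*$-algebra which it generates, and write $L_m=L_{b^m}$. Every $m$-test is the image of $b^m$ under a unital $*$-homomorphism defined on $\Ch_m$.

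Let $\Nh_m\subseteq\Ch_m$ be the closed subalgebra generated by $b^m_1,\dots,b^m_m$ and by the slices
$$
(\id\otimes\omega)\big(L_m(a)^{-1}-1\big),\qquad\omega\in\A^*.
$$
By the slice map property, $L_m(a)\in\GL(\Nh_m\otimes\A)$. We denote its class by $\xi_m\in K_1(\Nh_m\otimes\A)$.

If $b$ is an $m$-test in an operator algebra $\Nh\subseteq\Ch$, and $L_b(a)\in\GL(\Nh\otimes\A)$, then the corresponding map $\Ch_m\to\Ch$ takes $\Nh_m$ into $\Nh$ and $\xi_m$ to $[L_b(a)]$. Applying this to the $(m+1)$-test $(b^m,0)$, we get a morphism $r_m:\Nh_{m+1}\to\Nh_m$ which takes $\xi_{m+1}$ to $\xi_m$.

\begin{Lemma}\label{generate}
A natural transformation $\bK(\A)\to\bK(\B)$ is determined by its values on the classes $\xi_m$.
\end{Lemma}
\begin{proof}
By density, every class in $K_1(\Nh\otimes\A)$ is represented by some $L_b(a)\in\GL(M_n(\Nh)\otimes\A)$. After padding with zeros, $b$ is an $m$-test for large $m$. So the class is the image of $\xi_m$ under a morphism $\Nh_m\to M_n(\Nh)$. The corner embedding $\Nh\to M_n(\Nh)$ is a morphism which induces isomorphisms on the groups in question. The claim now follows from naturality and Remark \ref{degree}.
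\end{proof}

We next describe $K_1(\Nh_m\otimes\B)$. Let $\rho_0$ be a faithful representation of $\A$ on a separable Hilbert space $H_0$. Put $H=(H_0\oplus\C)\otimes\ell^2$ and $\rho=(\rho_0\oplus0)\otimes1$, and extend $\rho$ unitally to $\A^+$. For a separable nuclear $C^*$-algebra $\B$, let
$$
\J=\Kh(H)\otimes\B,\qquad \E=\rho(\A^+)\otimes1+\J\subseteq B(H)\otimes\B^+ .
$$
We abbreviate $\rho\otimes1$ to $\rho$. For $k\in\J^\N$, define
$$
\delta_m(k)=L_m(\rho(a))^{-1}L_m(\rho(a)+k)=1-\sum_{l=1}^m y_l(1\otimes k_l),
$$
where $y_l=L_m(\rho(a))^{-1}(b^m_l\otimes1)\in\Nh_m\otimes B(H)$. Set
$$
X_m(\B)=\{k\in\J^\N\mid\delta_m(k)\in\GL(\Nh_m\otimes\J)\}.
$$
We give $\J^\N$ the product topology. The set $X_m(\B)$ is open, and it restricts only the first $m$ coordinates. Since $r_m$ takes $\delta_{m+1}(k)$ to $\delta_m(k)$, we have $X_{m+1}(\B)\subseteq X_m(\B)$. Points of $X_m(C([0,1],\B))$ are paths in $X_m(\B)$, and points of $X_m(S\B)$ are loops based at $0$.

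\begin{Lemma}\label{components}
The map $k\mapsto[\delta_m(k)]$ induces a bijection from the set of path components of $X_m(\B)$ onto $K_1(\Nh_m\otimes\J)=K_1(\Nh_m\otimes\B)$.
\end{Lemma}
\begin{proof}
Let $W_m\subseteq\Nh_m$ be the span of the slices of $y_1,\dots,y_m$ by the functionals $\langle\,\cdot\,\zeta,\zeta'\rangle$, for $\zeta,\zeta'\in H$. Taking for $\zeta=\zeta'$ a unit vector annihilated by $\rho(\A)$, we get $b^m_l\in W_m$. Moreover,
$$
L_m(\rho(a))^{-1}-1=\sum_l y_l(1\otimes\rho(a_l)),
$$
so the vector slices of this element lie in $W_m$. Vector functionals separate the points of $\A$. By the Hahn--Banach theorem, all slices of $L_m(a)^{-1}-1$ therefore lie in the closure of $W_m$. Thus $W_m$ generates $\Nh_m$, and Lemma \ref{Higman} applies to $W=W_m\odot\B\subseteq\Nh_m\otimes\B$.

A \emph{realization} of $x\in M_n(W)$ consists of an operator $V\in B(\C^n,H)$ and elements $Z_1,\dots,Z_m\in B(\C^n,H)\odot\B$ such that
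$$
x=V^*t,\qquad\text{where } t=\sum_l y_lZ_l
$$
(we suppress tensor factors equal to $1$). Fix isometries $s_1,s_2\in1\otimes B(\ell^2)\subseteq B(H)$ with orthogonal ranges. They commute with the $y_l$. If $(V,Z)$ and $(V',Z')$ realize $x$ and $x'$, then $(s_1V+s_2V',s_1Z+s_2Z')$ realizes $x+x'$. A matrix whose only nonzero entry is the tensor product of a vector slice of $y_l$ and an element of $\B$ has an evident realization. Hence every $x$ has one.

To a realization we associate $k\in\J^\N$, with $k_l=Z_lV^*$ for $l\le m$ and $k_l=0$ otherwise. Then $\delta_m(k)=1-tV^*$, and
$$
\begin{pmatrix}1&0\\-V^*&1\end{pmatrix}
\begin{pmatrix}1-tV^*&t\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\V^*&1\end{pmatrix}
=\begin{pmatrix}1&t\\0&1-x\end{pmatrix}.
$$
The conjugating matrix is connected to the identity. So $k\in X_m(\B)$ if and only if $x\in Y(W)$, and in that case $[\delta_m(k)]=[1-x]$.

We claim that the path component of $k$ depends only on the class of $x$. Passing to $x\oplus0$, with $V$ and $Z$ extended by zero, does not change $k$. Suppose that the segment from $x$ to $x'$ lies in $Y(W)$, and choose any realizations of these two matrices. Then
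$$
\big(s_1V+s_2V',\ (1-\sigma)s_1Z+\sigma s_2Z'\big),\qquad0\le\sigma\le1,
$$
realizes that segment. At $\sigma=0$, we can shrink $V'$ to zero, and then move $s_1$ to $1$ along a strongly continuous path of isometries in $1\otimes B(\ell^2)$. This is a norm continuous path of realizations of $x$, which ends at $(V,Z)$. The same argument applies at $\sigma=1$. The associated sequences form a path in $X_m(\B)$, proving the claim.

We have obtained a map from $Y(W)/{\sim}$ to the set of path components, whose composition with $\delta_m$ is the bijection of Lemma \ref{Higman}. It remains to see that this map is onto. Every component contains a point $k$ which vanishes beyond the $m$'th coordinate, and such that $k_l\in\Kh(H)\odot\B$ and $k_l=k_lVV^*$ for some isometry $V:\C^n\to H$. This point is associated to the realization $Z_l=k_lV$.
\end{proof}

We now show that the points of $X_m(\B)$ give approximate homomorphisms, up to similarity. By a \emph{quadratic polynomial} we mean a finite sum
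$$
q(x)=c\otimes1+\sum_l c_l\otimes x_l+\sum_{j,l}c_{jl}\otimes x_jx_l
$$
with coefficients in a unital $C^*$-algebra. Let $\Qh_n$ be the class of those $q$ which involve only $x_1,\dots,x_n$, have coefficients of norm at most $n$, and satisfy $\|q(a)\|\le1-1/n$. These classes increase with $n$. Let $q_n\in\Qh_n$ be the direct sum of all members of $\Qh_n$ with coefficients in $B(\ell^2)$. Every member of $\Qh_n$ is the image of $q_n$ under a $*$-homomorphism of the coefficients.

\begin{Lemma}\label{similarity}
For every $n$ there is $m$ with the following property. Let $\B$ be separable and nuclear, let $k\in X_m(\B)$, and put $d=\rho(a)+k$. Then there is a positive invertible $h\in1+\J$ such that
$$
1\otimes h-q_n(d)^*(1\otimes h)q_n(d)
$$
is positive and invertible.
\end{Lemma}
\begin{proof}
For $q\in\Qh_n$, the element $1-q(x)$ is the Schur complement of the lower right block in
$$
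\begin{pmatrix}
1-c\otimes1-\sum_l c_l\otimes x_l&\ -\big(\sum_j c_{jl}\otimes x_j\big)_{l\le n}\\[2pt]
-(1\otimes x_l)_{l\le n}&1_n
\end{pmatrix},
$$
where the off-diagonal blocks are a row and a column. Applying the character of $\A^+$ which annihilates $\A$ gives $\|c\|\le1-1/n$. Multiplying the first row by $(1-c)^{-1}$ turns this matrix into one of the form $L_b(x)$. The norms of the $b_l$ and of $L_b(a)^{-1}$ have a bound independent of $q\in\Qh_n$. Choose $m\ge n$ exceeding this bound. If $k\in X_m(\B)$, then $L_b(d)$ is invertible for all $m$-tests $b$. Hence
\begin{equation}\label{invertible}
1-q(d)\text{ is invertible for every }q\in\Qh_n.
\end{equation}

Write $y=q_n(d)\in\Ch\otimes\E$, where $\Ch$ is the coefficient algebra of $q_n$. Suppose that there is no $h$ as in the statement. Then the real linear space of pairs
$$
\big(h,\ 1\otimes h-y^*(1\otimes h)y\big),\qquad h\in\R1+\J_{\mathrm{sa}},
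$$
misses the open cone of pairs of positive invertible elements. By the Hahn--Banach theorem, there are positive functionals $\omega_0$ on $\E$ and $\omega$ on $\Ch\otimes\E$, not both zero, with
$$
\omega_0(h)+\omega(1\otimes h)=\omega\big(y^*(1\otimes h)y\big),\qquad h\in\C1+\J.
$$
Taking $h=1$ shows that $\omega\ne0$. Let $\pi$ be the GNS representation of $\omega$, with cyclic vector $\zeta$, and let $\pi_\Ch$ and $\pi_\E$ be its restrictions to the two factors. Put $\eta=\pi(y)\zeta$. Then
\begin{equation}\label{domination}
\langle\pi_\E(h)\zeta,\zeta\rangle\le\langle\pi_\E(h)\eta,\eta\rangle
\qquad\text{for all positive }h\in\C1+\J.
\end{equation}

Let $P$ be the projection onto the common kernel of $\pi_\E(\J)$. It commutes with the range of $\pi$. Since $y-q_n(\rho(a))\in\Ch\otimes\J$, we have $\|P\eta\|\le(1-1/n)\|P\zeta\|$. On the other hand, taking $h=1-e$ in \eqref{domination}, where $e$ runs through an approximate unit of $\J$, gives $\|P\zeta\|\le\|P\eta\|$. So $P\zeta=0$. Therefore $P=0$, and $\pi_\E|_\J$ is nondegenerate.

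By \eqref{domination}, the rule $\pi_\E(j)\eta\mapsto\pi_\E(j)\zeta$, for $j\in\J$, defines a contraction $U$, which we extend by zero on the orthogonal complement. It commutes with $\pi_\E(\E)$, and $U\eta=\zeta$. Let $\Ch_1$ be the $C^*$-algebra generated by $U$ and $\pi_\Ch(\Ch)$. Since $\J$ is nuclear, the product representation of $\Ch_1\odot\J$ is continuous for the spatial norm. Being nondegenerate, it extends to $\Ch_1\otimes\E$, in which $\Ch_1\otimes\J$ is an ideal.

Now let $q$ be obtained from $q_n$ by replacing each coefficient $c$ by $U\pi_\Ch(c)\in\Ch_1$. Then $q\in\Qh_n$. In the representation just constructed, $q(d)$ acts as $U\pi(y)$, which fixes $\zeta$. This contradicts \eqref{invertible}.
\end{proof}

A $*$-homomorphism $\varphi:\A\to\E$ with $(\varphi-\rho)(\A)\subseteq\J$ will be called a \emph{perturbation} of $\rho$. It defines a class $[\varphi,\rho]\in KK(\A,\B)$ and a sequence $k^\varphi=\varphi(a)-\rho(a)$. This sequence lies in every $X_m(\B)$, and by \eqref{pair},
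\begin{equation}\label{perturbation}
[\delta_m(k^\varphi)]=[\varphi,\rho]_*(\xi_m).
\end{equation}
Adding $\rho$ to both members of a Cuntz pair and applying Theorem \ref{absorption}, we see that every element of $KK(\A,\B)$ has the form $[\varphi^+,\rho]-[\varphi^-,\rho]$ for two perturbations $\varphi^\pm$.

An \emph{admissible path over $\B$} is a continuous map $k:[1,\infty)\to\J^\N$ such that $k(t)\in X_m(\B)$ whenever $t\ge m$.

\begin{Lemma}\label{class}
To each admissible path $k$ over a separable nuclear $C^*$-algebra $\B$, one can associate $x(k)\in KK(\A,\B)$ so that the following hold.
\begin{enumerate}
\item $x(k)$ is natural with respect to $*$-homomorphisms in the variable $\B$.
\item If $\varphi$ is a perturbation of $\rho$, and $k(t)=k^\varphi$ for all large $t$, then $x(k)=[\varphi,\rho]$.
\item $x(k)_*(\xi_m)=[\delta_m(k(m))]$ for all $m$.
\end{enumerate}
\end{Lemma}
\begin{proof}
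Put $d(t)=\rho(a)+k(t)$. A \emph{metric} for $k$ is a continuous path $h(t)$ of positive invertible elements of $1+\J$ such that, for each $n$,
$$
q_n(d(t))^*(1\otimes h(t))q_n(d(t))\le1\otimes h(t)\qquad\text{for all large }t.
$$
This inequality is convex in $h(t)$, and it implies the same inequality for smaller $n$. Its strict form, as in Lemma \ref{similarity}, is an open condition in $t$. So that lemma and a partition of unity on $[1,\infty)$ show that metrics exist. Fix one, and set
$$
e_l(t)=h(t)^{1/2}d_l(t)h(t)^{-1/2}\in\rho(a_l)+\J.
$$
Any quadratic polynomial $q$ with $\|q(a)\|<1$ belongs to some $\Qh_n$, and so $\|q(e(t))\|\le1$ for large $t$. By scaling,
\begin{equation}\label{limsup}
\limsup_{t\to\infty}\|q(e(t))\|\le\|q(a)\|\qquad\text{for every quadratic polynomial }q.
\end{equation}
The polynomials of degree one show that $a_l\mapsto[e_l]$ extends to a unital contraction
$$
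\Phi:\A^+\to C_b([1,\infty),\E)/C_0([1,\infty),\E).
$$
Approximating $a_ja_l$ by linear combinations of the $a_i$, and using \eqref{limsup} again, we see that $\Phi$ is multiplicative. A unital contraction between $C^*$-algebras preserves adjoints, so $\Phi$ is a $*$-homomorphism.

Let $\E_\Phi$ be the $C^*$-algebra of those $f\in C_b([1,\infty),\E)$ for which there is $p(f)\in\A$ with $[f]=\Phi(p(f))$ and $f(t)-\rho(p(f))\in\J$ for all $t$. It contains the $e_l$, and we have an extension
$$
0\to C_0([1,\infty),\J)\to\E_\Phi\xrightarrow{\,p\,}\A\to0.
$$
Let $\Ch$ be any $C^*$-algebra, and let $f=\sum c_l\otimes e_l\in\Ch\odot\E_\Phi$. Modulo $\Ch\otimes C_0([1,\infty),\J)$, we may replace $f$ by $\chi\sum c_l\otimes\rho(a_l)+(1-\chi)f$, for any compactly supported continuous function $0\le\chi\le1$. By \eqref{limsup}, the norm of $f$ in the quotient is therefore at most $\|\sum c_l\otimes a_l\|$. Such elements are dense in the quotient, so the extension remains exact after tensoring with $\Ch$. By Theorem \ref{lifting} it is semisplit. The ideal is contractible, so $p$ is a $KK$-equivalence. We define
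$$
x(k)=[\mathrm{ev}_t,\rho\circ p]\circ[p]^{-1}\in KK(\A,\B),
$$
which does not depend on $t$.

A $*$-homomorphism $\B\to\B'$ carries the pair $(k,h)$ to a pair of the same kind over $\B'$, and induces a map between the extensions. So the construction is natural in the pair. The segment between two metrics for $k$ is a metric over $C([0,1],\B)$. Hence $x(k)$ does not depend on $h$, and (1) follows.

For (2), take $h=1$. Then $\varphi$, regarded as a map into the constant functions, is a $*$-homomorphism $\A\to\E_\Phi$ which splits $p$. Thus $x(k)=[\varphi,\rho]$.

For (3), choose $v(x)=1+\sum c_l\otimes x_l$, with $c_l\in\Nh_m$, such that $1-L_m(a)v(a)$ and $1-v(a)L_m(a)$ have norm less than $1/2$. By \eqref{limsup}, there is $T\ge m$ such that the same bounds hold at $e(t)$ for all $t\ge T$. Put $e^T(t)=e(\max(t,T))$. Then $L_m(e^T)\in\GL(\Nh_m\otimes\E_\Phi)$, and this element lifts $L_m(a)$. By \eqref{pair},
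$$
x(k)_*(\xi_m)=\big[L_m(\rho(a))^{-1}\,(1\otimes h(T)^{1/2})\,L_m(d(T))\,(1\otimes h(T)^{-1/2})\big].
$$
Letting the exponents $\pm1/2$ go to zero gives a path in $\GL(\Nh_m\otimes\J)$ which ends at $\delta_m(k(T))$. Finally, $k(T)$ is joined to $k(m)$ within $X_m(\B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $\tau:\bK(\A)\to\bK(\B)$ be natural. By Lemma \ref{components}, we can choose $k(m)\in X_m(\B)$ with $[\delta_m(k(m))]=\tau(\xi_m)$. Naturality with respect to $r_m$ gives
$$
[\delta_m(k(m+1))]=(r_m)_*\tau(\xi_{m+1})=\tau(\xi_m).
$$
By the same lemma, $k(m)$ and $k(m+1)$ are joined by a path in $X_m(\B)$. Concatenating these paths gives an admissible path $k$. By Lemmas \ref{class}(3) and \ref{generate}, $\bK(x(k))=\tau$.

We saw in Section 2 that the closure of zero acts trivially. Conversely, suppose that $x=[\varphi^+,\rho]-[\varphi^-,\rho]$ satisfies $\bK(x)=0$. By \eqref{perturbation} and Lemma \ref{components}, for each $n$ there is a path $\beta_n:[0,1]\to X_n(\B)$ from $k^{\varphi^+}$ to $k^{\varphi^-}$. For $n\in\bar\N$, define
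$$
k(t)(n)=\begin{cases}
k^{\varphi^+}&t\le n,\\
\beta_n(t-n)&n\le t\le n+1,\\
k^{\varphi^-}&t\ge n+1.
\end{cases}
$$
This is an admissible path over $C(\bar\N,\B)$. By Lemma \ref{class}(1) and (2), the class $x(k)$ evaluates to $[\varphi^-,\rho]$ at each $n\in\N$, and to $[\varphi^+,\rho]$ at $\infty$. Subtracting the constant class $[\varphi^-,\rho]$ shows that $x$ lies in the closure of zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Represent $x$ by a semisplit extension of $\A'$ by $\Kh\otimes S\A$. The middle algebra has the slice map property. In view of the six term exact sequences, it suffices to prove the following: if $\bK(\A)=0$, then $KK(\A,\B)=0$ for all separable nuclear $\B$. So assume that $\bK(\A)=0$, and let $\varphi$ be a perturbation of $\rho$. We must show that $[\varphi,\rho]=0$.

Two paths of invertible matrices over a Banach algebra $R$, which start at $1$ and have the same endpoint, have a \emph{difference} in $K_1(SR)$. It is the class of the loop which follows the first path and returns along the second. Differences are additive and natural.

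Since $\xi_m=0$, there is a path $u_m$ from $1$ to $L_m(a)\oplus1$ through invertible matrices over $\Nh_m\otimes\A$. Then
$$
w_m=(\id\otimes\rho)(u_m)^{-1}(\id\otimes\varphi)(u_m)
$$
is a path from $1$ to $\delta_m(k^\varphi)\oplus1$ over $\Nh_m\otimes\J$. The difference of $r_m(u_{m+1})$ and $u_m$ lies in $K_1(\Nh_m\otimes S\A)=0$. Hence the difference of $r_m(w_{m+1})$ and $w_m$ is zero.

By Lemma \ref{components}, there is a path $\beta_m$ in $X_m(\B)$ from $0$ to $k^\varphi$. By the surjectivity in that lemma, applied to $S\B$, we can precede $\beta_m$ by a loop so that $\delta_m(\beta_m)$ and $w_m$ have difference zero. Then
$$
\delta_m(\beta_{m+1})=r_m(\delta_{m+1}(\beta_{m+1}))\quad\text{and}\quad\delta_m(\beta_m)
$$
have difference zero. By the injectivity in Lemma \ref{components}, again for $S\B$, the paths $\beta_m$ and $\beta_{m+1}$ are homotopic in $X_m(\B)$ with fixed endpoints.

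These homotopies concatenate to an admissible path over $C([0,1],\B)$. Its evaluations at $0$ and $1$ are the constant paths $0=k^\rho$ and $k^\varphi$. By Lemma \ref{class}, $[\varphi,\rho]=[\rho,\rho]=0$.

The last assertion of the theorem follows by taking $\B=\A'$ and $\B=\A$.
\end{proof}

\section{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{classification}]
By Theorem \ref{main}(1), a natural isomorphism is of the form $\bK(x)$. By Theorem \ref{main}(2), $x$ is a $KK$-equivalence, and it preserves the class of the unit. Now apply the Kirchberg--Phillips theorem (\cite{Phillips}) or Theorem \ref{rigidity}. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{permutations}]
We begin with some properties of $\F=(\D^{\otimes n})^G$, using the basic facts on $\D$ from \cite{TW}. Since $\D\cong\D^{\otimes\infty}$, there is a unital equivariant embedding of $\D^{\otimes n}$ into its own central sequence algebra. In particular, each nontrivial permutation moves some central sequence, and so is outer. By \cite{Kishimoto}, $\D^{\otimes n}\times G$ is simple. The algebra $\F$ is a full corner of it, and so is simple and nuclear.

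By \cite{Winter}, $\D$ absorbs $\Zh$, and if $\D$ is infinite then it absorbs $\OO_\infty$. By \cite[Theorem 1.1]{HW}, the same is true of $\F$. If $\D$ is finite, it has a unique trace. In both cases, the embedding $\F\to\F\otimes\D$ is therefore bijective on traces.

If $\D$ embeds unitally in $\F$, then $(\D,G)$ is absorbing. Indeed, the image of $\F$ in $\M(\A)_\infty\cap\A'$ is fixed by $G$, so it commutes with $\A\times_\alpha G$, and \cite[Theorem 2.1]{HW} applies. Conversely, if $(\D,G)$ is absorbing, then $\D^{\otimes n}\times G$ and its corner $\F$ absorb $\D$. In particular, $\D$ embeds unitally in $\F$.

Let $\I$ be the mapping cone of $\C\to\D$. If a separable algebra $\B$ absorbs $\D$, then $\B\to\B\otimes\D$ is approximately unitarily equivalent to an isomorphism. It then induces an isomorphism on $\bK$, so $\bK(\I\otimes\B)=0$. This proves the necessity in (1).

For sufficiency, apply the hypothesis with $\Nh\otimes\I$ in place of $\Nh$. We find that $\bK(\I\otimes\F)$ embeds in $\bK(\I\otimes\F\otimes\D)=0$. By Theorem \ref{main}(2), $\F\to\F\otimes\D$ is a $KK$-equivalence. By Theorem \ref{rigidity}, $\F\cong\F\otimes\D$, and so $(\D,G)$ is absorbing.

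We next show that $(\D,G)$ is absorbing if $(\D,G_0)$ is, for every cyclic subgroup $G_0\subseteq G$. In that case $\I\otimes(\D^{\otimes n}\times G_0)$ is $KK$-contractible, by Theorem \ref{main}(2). By the Green--Julg theorem, $KK^{G_0}_*(\Ch,\I\otimes\D^{\otimes n})=0$ for every separable $\Ch$ with the trivial action. By Theorem \ref{cyclic}, the same holds for $G$. Taking $\Ch=\I\otimes(\D^{\otimes n}\times G)$ shows that this algebra is $KK$-contractible. Hence so is $\I\otimes\F$, and (1) applies.

If $g\in G$ fixes a point, then the corresponding tensor factor is a unital copy of $\D$ fixed by $g$. This proves (2).

For (3), we may assume that $G$ is cyclic. By restricting to one orbit, it suffices to embed $\D$ unitally in the fixed point algebra of an $m$-cycle $\sigma$. Let $p$ be a prime dividing $m$. By induction on $m$, there is a unital $\sigma^p$-invariant embedding $\iota$ of $\D$ into the tensor factors indexed by one orbit of $\sigma^p$. The maps $\iota,\sigma\iota,\dots,\sigma^{p-1}\iota$ have commuting ranges and are permuted cyclically by $\sigma$. Together they embed $(\D^{\otimes p})^{\Z/p}$ into the fixed point algebra of $\sigma$. By hypothesis, the former algebra contains a unital copy of $\D$.
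\end{proof}

Part (2) does not require a common fixed point. For instance, it covers the action of $(\Z/2)^2$ on the disjoint union of its three quotients of order two.

Finally, let $\Gamma$ be a hyperbolic group with word length $\ell$. Let $\gamma\in KK^\Gamma(\C,\C)$ be the element of \cite{KS}, and let $j$ denote reduced descent. We use the main technical theorem of \cite{Lafforgue12}.

\begin{Thm}[\cite{Lafforgue12}, Section 1]\label{homotopy}
For every $s>0$, there are a countably generated graded Hilbert $C([0,1])$-module $E=E_0\oplus E_1$, a representation $\pi=\pi_0\oplus\pi_1$ of $\Gamma$ on $E$, and an odd operator $T$ on $E$, with the following properties. We have $\|\pi(g)\|\le Re^{s\ell(g)}$ for some constant $R$. The operators $T^2-1$ and $[T,\pi(g)]$ are compact. The fiber at $0$ is a Kasparov cycle representing $1-\gamma$, and the fiber at $1$ is zero.
\end{Thm}

The proof of the next lemma follows the argument of \cite{Lafforgue10}. We include it because our coefficients are not self-adjoint.

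\begin{Lemma}\label{gamma}
The class $j(\gamma)$ acts as the identity on $\bK(C^*_r(\Gamma))$.
\end{Lemma}
\begin{proof}
Write $\A=C^*_r(\Gamma)$. We first show that there is $\kappa$, depending only on $\Gamma$, with the following property. If $\pi$ is a representation on a Hilbert space with $\|\pi(g)\|\le Re^{s\ell(g)}$, and $f=\sum f_g\otimes\lambda_g$ has operator coefficients and is supported in the ball of radius $r\ge1$, then
\begin{equation}\label{growth}
\Big\|\sum f_g\otimes\lambda_g\otimes\pi(g)\Big\|\le\kappa R^2e^{\kappa sr}\|f\|.
\end{equation}
Give $\Gamma$ the right invariant word metric. Hyperbolic groups have finite asymptotic dimension with linear control (\cite{Roe,LS}). So there are $\nu$ and $c$, independent of $r$, such that $\Gamma$ is partitioned into $\nu$ families of sets of diameter at most $cr$, with the sets in each family more than $2r$ apart.

Take one of these sets, and a point $g_0$ in it. On vectors supported in this set, the operator in \eqref{growth} agrees with $V(f\otimes1)V^{-1}$, where $V$ is multiplication by the function $g\mapsto\pi(gg_0^{-1})$ on the $r$-neighborhood of the set. Both $V$ and $V^{-1}$ have norm at most $Re^{s(c+1)r}$. Vectors supported on different sets of one family have orthogonal images. Summing over the $\nu$ families gives \eqref{growth}.

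Now take a class in $K_1(\Nh\otimes\A)$. After replacing $\Nh$ by a matrix algebra over it, the class is represented by some $u\in1+\Nh\odot\C[\Gamma]$. Choose $v\in1+\Nh\odot\C[\Gamma]$ such that $1-uv$ and $1-vu$ have norm at most $1/2$. Let $r\ge1$ bound the supports of these two elements. Apply Theorem \ref{homotopy}, with $s$ so small that $e^{\kappa sr}<2$.

Let $T_0:E_0\to E_1$ and $T_1:E_1\to E_0$ be the components of $T$, and put
$$
U=\begin{pmatrix}1&-T_1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\T_0&1\end{pmatrix}\begin{pmatrix}1&-T_1\\0&1\end{pmatrix}.
$$
This invertible operator equals $\left(\begin{smallmatrix}0&-T_1\\T_0&0\end{smallmatrix}\right)$ modulo compacts. So the representations $\sigma_+=U(\pi_0\oplus0)U^{-1}$ and $\sigma_-=0\oplus\pi_1$ agree modulo $\Kh(E)$. Define unital homomorphisms
$$
\theta_\pm:(\Nh\odot\C[\Gamma])^+\to(\Nh\otimes\A\otimes\mathcal L(E))^+,\qquad
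f_g\otimes\lambda_g\mapsto f_g\otimes\lambda_g\otimes\sigma_\pm(g).
$$
Applying \eqref{growth} to the powers of $1-uv$ and $1-vu$, we see that the images of these two elements under $\theta_\pm$ have spectral radius less than $1$. Hence $\theta_\pm(u)$ are invertible, and
$$
\theta_-(u)^{-1}\theta_+(u)\in\GL(\Nh\otimes\A\otimes\Kh(E)).
$$
This element defines a class in $K_1(\Nh\otimes\A\otimes C([0,1]))$ whose value at $1$ is zero. In the fiber at $0$, the representation $\pi$ is unitary and $U$ is unitary modulo compacts. Deforming $U$ to its unitary part through compact perturbations turns $(\theta_+,\theta_-)$ into a Cuntz pair for $j(1-\gamma)$. By \eqref{pair}, $j(1-\gamma)_*[u]=0$. The lemma now follows from Remark \ref{degree}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hyperbolic}]
The group $\Gamma$ is weakly amenable (\cite{Ozawa}), so $\A$ has the slice map property. By \cite{RS}, there are a separable commutative $C^*$-algebra $\Ch$ and a class $x\in KK(\Ch,\A)$ which induces an isomorphism on $K$-theory.

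The class $j(\gamma)$ factors through a $C^*$-algebra which satisfies the UCT, namely the crossed product of the domain of the Dirac morphism (\cite[Sections 8 and 9]{MN}). Any class from such an algebra to $\A$ lifts through $x$. So $j(\gamma)=x\circ y$ for some $y\in KK(\A,\Ch)$.

By Lemma \ref{gamma}, $\bK(x)\bK(y)=\id$. In particular, $y\circ x$ is the identity on $K_*(\Ch)$, and is therefore a $KK$-equivalence. It follows that $\bK(x)$ is invertible. By Theorem \ref{main}(2), $x$ induces an isomorphism $KK_*(\A,\B)\cong KK_*(\Ch,\B)$. The UCT sequence for $(\Ch,\B)$ is then the required sequence for $(\A,\B)$.
\end{proof}

\end{document}
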